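\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\def\CO{\mathcal{O}}
\def\CH{\mathcal{H}}
\def\CP{\mathcal{P}}
\def\CR{\mathcal{R}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\fN{\mathfrak{N}}
\def\F{\mathbb{F}}
\def\Br{\mathrm{Br}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\Sym{\mathrm{Sym}}
\def\res{\mathrm{res}}
\def\tr{\mathrm{tr}}
\def\pr{\mathrm{pr}}
\def\gr{\mathrm{gr}}
\def\ten{\otimes}

\begin{document}

\title{Stable equivalences and abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ and $B'$ be blocks of finite groups over an algebraically closed
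field which are Morita equivalent, derived equivalent, or just stably
equivalent of Morita type. We prove that if $B$ has abelian defect groups,
then $B$ and $B'$ have isomorphic defect groups, isomorphic fusion systems
and Morita equivalent Brauer correspondents. No condition is imposed on
the sources of the bimodules. We give applications to Brou\'e's
conjecture, to the Auslander--Reiten conjecture and to anchors of
irreducible characters.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $\CO$ be a complete discrete valuation ring of
characteristic zero with an algebraically closed residue field $k$ of
characteristic $p$ and a sufficiently large field of fractions. To an
irreducible character $\chi$ of a finite group $G$, Kessar, K\"ulshammer
and Linckelmann attach its \emph{anchors}, the defect groups of the
$G$-algebra $\CO Ge_\chi$. They show in \cite[Theorem 1.4]{KKL} that
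anchors are preserved by those Morita equivalences of blocks whose
bimodule has an endopermutation source. The same condition occurs in
Puig's theorem \cite[\S 7]{Pu} on the invariance of defect groups and
fusion systems. It refers to the way in which the groups sit inside their
block algebras, and it is a long-standing problem to decide how much local
structure is determined by the algebra alone. Over $k$ not all of it is,
since non-isomorphic $2$-groups can have isomorphic group algebras
\cite{GMR}. We solve this problem for blocks with abelian defect groups.

\begin{defi}
Two blocks $B$, $B'$ over $k$ are \emph{stably equivalent of Morita type}
if there are bimodules ${}_BM_{B'}$ and ${}_{B'}M'_B$, finitely generated
projective on either side, such that $M\ten_{B'}M'\cong B$ and
$M'\ten_BM\cong B'$ up to projective bimodule summands.
\end{defi}

This holds if the blocks, or their lifts to $\CO$, are Morita equivalent
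or derived equivalent \cite{Ri}. Let $(D,e_D)$ be a maximal Brauer pair of
a block of $kG$. If $D$ is abelian, then the \emph{inertial quotient}
$E=N_G(D,e_D)/C_G(D)$ is a $p'$-subgroup of $\mathrm{Aut}(D)$, and the
fusion system of the block is that of $D\rtimes E$. By the \emph{Brauer
correspondent} we mean the corresponding block of $N_G(D)$.

\begin{thm}\label{main}
Let $G$, $G'$ be finite groups, and let $B$, $B'$ be blocks of $kG$, $kG'$
with defect groups $D$, $D'$. Suppose that $B$ and $B'$ are stably
equivalent of Morita type and that $D$ is abelian.
\begin{enumerate}[\rm (a)]
\item The group $D'$ is abelian.
\item There is an isomorphism $D\cong D'$ which carries the inertial
quotient of $B$ to that of $B'$. Thus $B$ and $B'$ have isomorphic fusion
systems.
\item The Brauer correspondents of $B$ and $B'$ are Morita equivalent, and
so are their lifts to $\CO$.
\end{enumerate}
\end{thm}

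Parts of this were known under stronger hypotheses. Bessenrodt \cite{Bes}
proved that the Morita class of a block determines its defect group among
abelian groups. For derived equivalences over $\CO$, statement (a) follows
from Brauer's height zero conjecture \cite{KM,MNST}, whose proof uses the
classification of finite simple groups. Okuyama and Tsushima \cite{OT}
characterised nilpotent blocks with abelian defect groups by their
centres, and Zhang and Zhou \cite{ZZ} have recently shown that a block
which is Morita equivalent over $k$ to the group algebra of a $p$-group is
nilpotent. We know of no earlier proof of (b) or (c), even for Morita
equivalences over $\CO$ and elementary abelian defect groups. Our proof
does not use the classification.

Brou\'e's conjecture \cite{Br} predicts that a block with an abelian
defect group is derived equivalent to its Brauer correspondent. Theorem
\ref{main} supplies the matching uniqueness statement.

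\begin{cor}\label{broue}
Let $B$ and $B'$ be blocks over $k$.
\begin{enumerate}[\rm (a)]
\item If $B$ is derived equivalent to some block with a normal abelian
defect group, then $B$ is derived equivalent to its own Brauer
correspondent.
\item Suppose that $B$ and $B'$ have abelian defect groups and satisfy
Brou\'e's conjecture. Then $B$ and $B'$ are stably equivalent of Morita
type if and only if they are derived equivalent, if and only if their
Brauer correspondents are Morita equivalent.
\end{enumerate}
\end{cor}

The Auslander--Reiten conjecture asserts that stable equivalences preserve
the number of non-projective simple modules. A proof of the blockwise
Alperin weight conjecture is given in the recent preprint \cite{OAI}; this
makes the hypothesis of the next result automatic. We use \cite{OAI}
nowhere else.

\begin{cor}\label{AR}
In the situation of Theorem \ref{main}, suppose that $B$ and $B'$ satisfy
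Alperin's weight conjecture. Then they have the same number of isomorphism
classes of simple modules.
\end{cor}

For abelian defect groups we can also remove the condition on sources from
the theorem on anchors quoted above.

\begin{cor}\label{anchors}
Let $\chi$ and $\chi'$ be irreducible characters which correspond under an
arbitrary Morita equivalence of blocks over $\CO$, and suppose that the
block of $\chi$ has abelian defect groups. Then there is an isomorphism
from an anchor of $\chi$ to an anchor of $\chi'$ which identifies the
fusion systems of the two blocks.
\end{cor}

In Section \ref{generic} we localise the Hochschild cohomology of an
arbitrary block at the generic points of its variety. Section
\ref{abelian} computes the result for abelian defect groups. The three
statements of Theorem \ref{main} are proved in Sections \ref{defect},
\ref{inertial} and \ref{brauer}, and the corollaries at the end of
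Section \ref{brauer}.

\begin{rem}
Our starting point is the Quillen stratification of the Hochschild
cohomology variety of a block, due to Linckelmann \cite{Li1} and
Pakianathan and Witherspoon \cite{PaW}. The variety alone does not
suffice. The reflection groups $D_8$ and $C_2\times C_4$ on $\F_5^2$, for
example, have isomorphic graded rings of polynomial invariants. We recover
the inertial quotient from the nilpotent part of Hochschild cohomology,
and the Brauer correspondent from its action on modules.
\end{rem}

\begin{rem}
We do not settle whether Morita equivalences over $\CO$ preserve defect
groups, fusion systems or anchors when the defect groups are non-abelian.
\end{rem}

\section{Generic cohomology of blocks}\label{generic}

Modules over finite-dimensional algebras are finitely generated. For
graded rings, prime ideals, localisations and lengths are understood in
the graded sense. Let $A$ be a finitely generated graded commutative
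$k$-algebra of Krull dimension $r\geq 1$. We write $A_\eta$ for its
localisation at the homogeneous elements of even degree which lie in no
prime of dimension $r$. This is a product of local rings of finite length,
one for each such prime. We write $\overline A$ for the image of $A$ in
$A_\eta$, and $M_\eta=A_\eta\ten_AM$ for a graded $A$-module $M$. If $A$
is finite over $A_0$, then $A_\eta$ is the product of the localisations of
$A$ at the primes of $A_0$ of dimension $r$.

\begin{lem}\label{descent}
Suppose that $\Lambda=A_\eta$ is local, and that a finite group $W$ acts
on $\Lambda$, faithfully on its graded residue field. Let $q$ be a large
power of $p$, and let $\Lambda^{[q]}$ be the ring of $q$-th powers of the
even part of $\Lambda$. Then $\Lambda^{[q]}$ is a graded field over which
$\Lambda$ is finite. For every graded $\Lambda$-module $M$ with a
compatible action of $W$ we have
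$$M\cong\Lambda^{[q]}\ten_{(\Lambda^W)^{[q]}}M^W .$$
\end{lem}

\begin{proof}
The $q$-th power map identifies the even part of the residue field with
$\Lambda^{[q]}$, and finiteness follows since $k$ is perfect. For
$1\neq w\in W$ the elements $w(a)-a$ generate a non-zero homogeneous ideal
of $\Lambda^{[q]}$, hence the unit ideal. So $\Lambda^{[q]}$ is a Galois
extension of its ring of invariants in the sense of \cite{CHR}, and Galois
descent applies. In particular $M\mapsto M^W$ is exact. Thus $\Lambda^W$
maps onto the invariants of the residue field, and
$(\Lambda^{[q]})^W=(\Lambda^W)^{[q]}$.
\end{proof}

We set $H^*(G)=H^*(G,k)$. For a block $B$ of $kG$ we identify $HH^*(B)$
with the algebra $H^*(G,B)$, where $G$ acts by conjugation \cite{SW}. It
is finite over $H^*(G)$. For a $B$-module $Y$, the map $B\to\End_k(Y)$
induces the usual homomorphism $HH^*(B)\to\Ext^*_B(Y,Y)$.

\begin{lem}\label{stable}
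Let $B$ and $B'$ be blocks with non-trivial defect groups $D$ and $D'$
which are stably equivalent of Morita type. Then $|D|=|D'|$, the algebras
$HH^*(B)$ and $HH^*(B')$ have the same Krull dimension, and there is an
isomorphism of graded algebras
$$\Phi:HH^*(B)_\eta\to HH^*(B')_\eta$$
which maps $\overline{HH^*(B)}$ onto $\overline{HH^*(B')}$. If $Y$ and
$Y'$ are corresponding modules, then there is an algebra isomorphism
$\Ext^*_B(Y,Y)_\eta\cong\Ext^*_{B'}(Y',Y')_\eta$ compatible with $\Phi$.
\end{lem}

\begin{proof}
The equivalence preserves the cokernel of the Cartan matrix, whose
exponent is the order of a defect group. Tensoring with the bimodule $M$
identifies the Tate--Hochschild cohomology of either block with the Tate
self-extensions of $M$. The resulting isomorphism is compatible with the
actions on Tate self-extensions of corresponding modules. In non-negative
degrees, Tate cohomology is the quotient of ordinary cohomology by the
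maps of degree zero which factor through a projective module. These are
annihilated by all classes of positive degree, so they vanish after
localisation.
\end{proof}

For an elementary abelian $p$-subgroup $Q$ of a finite group $L$, let
$\fp_L(Q)$ be the prime of classes in $H^*(L)$ with nilpotent restriction
to $Q$. Its dimension is the rank of $Q$. We write $H^*(L,M)_Q$ for the
localisation of $H^*(L,M)$ at $\fp_L(Q)$. We use the following standard
consequences of Quillen stratification; see \cite[Chapter 5]{Ben}. Here
$L$ is a subgroup of $G$.
\begin{enumerate}[\rm (Q1)]
\item The primes of $H^*(L)$ over $\fp_G(Q)$ are the $\fp_L(Q_1)$, where
$Q_1$ runs over the $G$-conjugates of $Q$ in $L$. Two of them coincide if
and only if the subgroups are conjugate in $L$.
\item The group $N_G(Q)/C_G(Q)$ acts faithfully on
$H^*(C_G(Q))/\fp_{C_G(Q)}(Q)$.
\item If a $kG$-module $M$ is relatively $D$-projective, then every prime
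in the support of $H^*(L,M)$ contains $\fp_L(Q_1)$ for some elementary
abelian $Q_1\leq L$ which is $G$-conjugate to a subgroup of $D$.
\end{enumerate}
The next lemma is a form of Quillen's description of the generic stratum.

\begin{lem}\label{quillen}
Let $M$ be a $kG$-module which is projective relative to a $p$-subgroup of
rank $r\geq1$. Let $Q\leq G$ be elementary abelian of rank $r$, and set
$C=C_G(Q)$ and $W=N_G(Q)/C$. Then restriction induces an isomorphism
$H^*(G,M)_Q\cong(H^*(C,M)_Q)^W$.
\end{lem}

\begin{proof}
Set $\fp=\fp_G(Q)$. For $L\leq G$, the module $H^*(L,M)_\fp$ has finite
length by (Q3). By (Q1) it is the direct sum of the $H^*(L,M)_{Q_1}$,
taken over the $L$-classes of conjugates $Q_1$ of $Q$ in $L$.

By (Q1) there is a $W$-invariant class of even degree in $H^*(C)$ which
lies in all primes over $\fp$ except $\fp_C(Q)$. By (Q2) and the linear
independence of automorphisms, it has a homogeneous multiple $\xi$ of even
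degree such that $u=\sum_{w\in W}{}^w\xi$ is not in $\fp_C(Q)$. Replacing
$\xi$ by $\xi^q$ for a large power $q$ of $p$, we may assume that $\xi$
annihilates $H^*(L,M)_{Q_1}$ for all $L\leq C$ and all conjugates
$Q_1\neq Q$ of $Q$ in $L$.

For $m\in H^*(C,M)_Q$, the Mackey formula gives
\begin{equation}\label{mackey}
\res^G_C\,\tr_C^G(\xi m)=\sum_{w\in W}{}^w(\xi m)
\quad\text{in }H^*(C,M)_Q .
\end{equation}
Indeed, the term belonging to $g\notin N_G(Q)$ is zero if $Q$ is not
contained in $C\cap{}^gC$, and otherwise it factors through
$H^*(C\cap{}^gC,M)_Q$, which is annihilated by ${}^g\xi$. Since $u$ is an
invariant unit, \eqref{mackey} proves surjectivity. In the same way,
$\tr_C^G(\xi)$ and $u$ have the same restriction to $Q$ up to nilpotent
elements, so $\tr_C^G(\xi)\notin\fp$. If $m\in H^*(G,M)_Q$ has image zero
in $H^*(C,M)_Q$, then $\xi\,\res^G_C(m)=0$. Hence $\tr_C^G(\xi)m=0$, and
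so $m=0$.
\end{proof}

\begin{pro}\label{local}
Let $B=kGb$ be a block whose defect groups have rank $r\geq1$. Then
$HH^*(B)$ has Krull dimension $r$, and
$$HH^*(B)_\eta\cong\prod_{(Q,e)}
\big(HH^*(kC_G(Q)e)_\eta\big)^{N_G(Q,e)},$$
where $(Q,e)$ runs over the conjugacy classes of $B$-Brauer pairs with $Q$
elementary abelian of rank $r$. Every factor is non-zero. If there is only
one such class, then for every $B$-module $Y$ there is a compatible
isomorphism
$$\Ext^*_B(Y,Y)_\eta\cong
\big(\Ext^*_{kC_G(Q)}(eY,eY)_\eta\big)^{N_G(Q,e)} .$$
\end{pro}

\begin{proof}
The $kG$-modules $B$ and $\End_k(Y)$ are projective relative to a defect
group. By (Q3) their cohomology has dimension at most $r$, and the primes
of dimension $r$ in its support have the form $\fp_G(Q)$ with $Q$ of rank
$r$. Fix such a $Q$ and set $C=C_G(Q)$.

No element of $G\setminus C$ is centralised by $Q$, so
$H^*(C,k[G\setminus C])_Q=0$ by (Q1). Hence inclusion induces an algebra
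isomorphism
\begin{equation}\label{inclusion}
H^*(C,kC)_Q\cong H^*(C,kG)_Q .
\end{equation}
Its inverse is induced by the linear projection $\pr:kG\to kC$, and sends
$b$ to $\Br_Q(b)$. Thus $H^*(C,B)_Q$ is the product of the algebras
$HH^*(kCe)_Q$ for which $(Q,e)$ is a $B$-Brauer pair. Accordingly
$H^*(C,\End_k(Y))_Q$ is the product of the $\Ext^*_{kC}(eY,eY)_Q$.

The algebra $HH^*(kCe)_Q$ is non-zero, as one sees by restricting to the
central subgroup $Q$. A defect group of $e$ has rank $r$ and contains $Q$
in its centre, so $Q$ is its only elementary abelian subgroup of rank $r$.
Therefore $HH^*(kCe)_Q=HH^*(kCe)_\eta$. Now take $N_G(Q)$-invariants and
apply Lemma \ref{quillen}.
\end{proof}

\section{Abelian defect groups}\label{abelian}

Let $B=kGb$ have a maximal Brauer pair $(D,e_D)$ with $D\neq1$ abelian,
and let $E$ be its inertial quotient. By \cite[5.2.2]{Go} there is an
$E$-stable decomposition $D=\prod_jD_j$, where $D_j$ is a direct product
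of cyclic groups of order $p^j$. Consequently we have $E$-equivariant
algebra isomorphisms
\begin{equation}\label{HHD}
\CH:=HH^*(kD)\cong kD\ten H^*(D),\qquad
H^*(D)\cong\textstyle\bigwedge(\Xi)\ten S,\qquad S=\Sym(V).
\end{equation}
Here $\Xi$ consists of the nilpotent classes in $H^1(D)$, and
$V\cong k\ten\Hom(D,\F_p)$ is a faithful $kE$-module. The elements of $V$
have degree $2$, except that for $p=2$ those belonging to $D_1$ have
degree $1$. The ring $\CH_\eta$ is local, and $\CH$ embeds in it.

Let $Q=\Omega_1(D)$, let $(Q,e)\leq(D,e_D)$, and set $C=C_G(Q)$ and
$N=N_G(Q,e)$. Since $E$ acts faithfully on $Q$, the block $e$ of $C$ is
nilpotent with defect group $D$, and the Frattini argument gives
$N/C\cong E$. The theorem of K\"ulshammer and Puig on extensions of
nilpotent blocks \cite{KP}, \cite[\S 8.12]{Li2} yields a class
$\alpha\in H^2(E,k^\times)$ and an $E$-graded Morita equivalence
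\begin{equation}\label{KP}
\CO Ne\sim\CO_\alpha(D\rtimes E).
\end{equation}
Its identity component is a Morita equivalence $\CO Ce\sim\CO D$. In
particular $HH^*(kCe)\cong\CH$ equivariantly for $E$, and similarly for
the self-extensions over $kCe$ and $kD$ of modules which correspond under
\eqref{KP}.

\begin{pro}\label{ab}
With this notation the following hold.
\begin{enumerate}[\rm (i)]
\item There is an isomorphism $HH^*(B)_\eta\cong(\CH_\eta)^E$, and it maps
$\overline{HH^*(B)}$ onto $\CH^E$.
\item For every $B$-module $Y$ there is a $k_\alpha(D\rtimes E)$-module
$T$ with an algebra isomorphism
$\Ext^*_B(Y,Y)_\eta\cong(\Ext^*_{kD}(T,T)_\eta)^E$ compatible with
{\rm (i)}. Conversely, for every $T$ there is such a $Y$.
\item The lift to $\CO$ of the Brauer correspondent of $B$ is Morita
equivalent to $\CO_\alpha(D\rtimes E)$.
\end{enumerate}
\end{pro}

\begin{proof}
Up to conjugacy, $(Q,e)$ is the only Brauer pair occurring in Proposition
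\ref{local}. This gives the isomorphism in (i) and the first part of (ii).
The isomorphism sends $\zeta\in HH^*(B)$ to
$e\cdot\pr_*\res^G_C(\zeta)$, which lies in $\CH^E$.

Conversely, let $\zeta\in HH^*(kCe)^E$, and compute the image of
$b\,\tr_C^G(\zeta)$ by the Mackey formula. The elements of $N$ contribute
$|E|\zeta$. The other elements of $N_G(Q)$ move $e$ and contribute zero.
For $g\notin N_G(Q)$, the module ${}^g(kCe)$ is relatively
${}^gD$-projective, and no ${}^gC$-conjugate of ${}^gD$ contains $Q$. So
the corresponding term vanishes after localisation, by (Q3). This proves
(i).

Given $T$, let $Z$ be the corresponding $kNe$-module, and set
$X=\Ind_N^G(Z)$ and $Y=bX$. The same analysis of double cosets shows that
$eX=Z\oplus Z_1$ as a $kN$-module, where $Z_1$ is projective relative to
subgroups not containing $Q$. Also $eX=eY\oplus e(1-b)X$, and $e(1-b)$
becomes zero in $H^*(C,kG)_Q$ by \eqref{inclusion}. Thus $Z$, $eX$ and
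$eY$ have the same localised self-extensions over $kC$. This proves (ii).

A block covering a nilpotent block of a normal subgroup of $p'$-index is
Morita equivalent to its Brauer correspondent, by \cite{Zh}. This applies
to $\CO Ne$. Since $N$ contains $N_G(D,e_D)$, the Brauer correspondents of
$\CO Ne$ and of the lift of $B$ are both Morita equivalent to
$\CO N_G(D,e_D)e_D$. So (iii) follows from \eqref{KP}.
\end{proof}

\section{Proof of Theorem \ref{main} (a)}\label{defect}

From now on $B=kGb$ and $B'=kG'b'$ are as in Theorem \ref{main}. A block
has defect zero exactly when its stable category is zero, so we may assume
that $D$ and $D'$ are non-trivial. We keep the notation of Section
\ref{abelian} for $B$. By Lemma \ref{stable} and Propositions \ref{local}
and \ref{ab}, the groups $D$ and $D'$ have the same order and the same
rank $r$, and
\begin{equation}\label{iso}
\overline{HH^*(B')}\cong\CH^E,\qquad HH^*(B')_\eta\cong(\CH_\eta)^E .
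\end{equation}
The last ring is local. Hence there is only one class of $B'$-Brauer pairs
$(Q',e')$ with $Q'$ elementary abelian of rank $r$. Set $C'=C_{G'}(Q')$
and $W=N_{G'}(Q',e')/C'$, and let $P$ be a defect group of $e'$. Then $P$
is conjugate to a subgroup of $D'$, and $\Omega_1(P)=Q'$ is central in
$C'$.

\begin{lem}\label{nilpotent}
The block $e'$ of $C'$ is nilpotent.
\end{lem}

\begin{proof}
Otherwise there is an $e'$-Brauer pair $(R,f)$ and a $p'$-element
$g\in N_{C'}(R,f)$ which acts non-trivially on $R$. We may assume that
$Q'\leq R$. Then $g$ centralises $\Omega_1(R)=Q'$, and this is impossible
for odd $p$ by \cite[5.3.10]{Go}. So let $p=2$.

Let $R_0\leq R$ be minimal among the $g$-stable subgroups on which $g$
acts non-trivially. It is not elementary abelian. By \cite[5.3.7]{Go}, the
group $Z_0=[R_0,R_0]$ is both the centre and the Frattini subgroup of
$R_0$, and $g$ centralises $Z_0$ and acts irreducibly and non-trivially on
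$R_0/Z_0$. Choose an involution $v\in Z_0$. It lies in $Q'$ and is central
in $\Gamma=R_0\langle g\rangle$. Write $H^*(\langle v\rangle)=k[x]$.

We first show that a class in $H^*(\Gamma)$ restricts to $x^n$ for some
$n\equiv2\pmod4$. We have
$$H^*(Q',kG')=\big(H^*(Q')\ten kC'\big)\oplus H^*(Q',k[G'\setminus C']).$$
The second summand is the torsion submodule over the domain $H^*(Q')$, so
it is an ideal. Restriction to $Q'$ followed by projection is therefore an
algebra homomorphism $HH^*(B')\to H^*(Q')\ten Z(kC')$. Composing with the
central character of $e'$ gives $\omega:HH^*(B')\to H^*(Q')$. This map is
$H^*(G')$-linear, so $H^*(Q')$ is finite over its image. Its kernel is
thus the unique prime of dimension $r$, and its image is isomorphic to
$S^E$ by \eqref{iso}.

Extend the central character of $f$ to a linear form on $kC_{G'}(R)$,
chosen $g$-invariant by averaging, and then by zero to a linear form
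$\tau$ on $kG'$. This form is $R\langle g\rangle$-invariant and vanishes
on $G'\setminus C'$. On $Z(kC')$ it agrees with the central character of
$e'$. Hence $\omega(\zeta)$ is the restriction to $Q'$ of the class
$\tau_*\res(\zeta)\in H^*(R\langle g\rangle)$.

Now compose $S^E\to H^*(Q')\to k[x]$ with evaluation at $x=1$. As $k[x]$
is finite over $S^E$, the resulting homomorphism is evaluation at a
non-zero point $a$ of $\mathrm{Spec}(S)$. Some element of degree $2$ in
$S$ vanishes nowhere on the $E$-orbit of $a$. The product of its
$E$-conjugates lies in $S^E$, has degree $n=2|E|\equiv2\pmod4$, and does
not vanish at $a$. This gives $\theta\in H^n(\Gamma)$ restricting to
$x^n$.

Following \cite{BH}, we pull $\theta$ back along the multiplication
$\langle v\rangle\times\Gamma\to\Gamma$. The coefficient of $x^{n-2}$ is a
class in $H^2(\Gamma)$ whose restriction is $\binom n2x^2=x^2$. So there
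is a central extension of $\Gamma$ by a group of order $2$ in which both
preimages of $v$ have order $4$. Let $\tilde R$ be the preimage of $R_0$.
For $z\in Z_0$, taking commutators with a preimage of $z$ defines a
$g$-invariant homomorphism $R_0/Z_0\to\F_2$, which must be trivial. Hence
the preimage of $Z_0$ is central in $\tilde R$, with elementary abelian
quotient. It follows that $[\tilde R,\tilde R]$ is elementary abelian. But
this group contains a preimage of $v$, a contradiction.
\end{proof}

We write $\ell$ for length, and $\widehat X$ for the sum of the elements
of a subset $X$ of a group.

\begin{lem}\label{count}
Let $P$ be a non-trivial finite $p$-group with $\Omega_1(P)\leq Z(P)$, and
set $\CP=HH^*(kP)_\eta$. Then $\CP$ is local, and
$$\ell(\CP)\leq|P|\cdot\ell(\widehat P\,\CP),$$
with equality if and only if $P$ is abelian.
\end{lem}

\begin{proof}
Let $J$ be the radical of $kP$. We have $HH^*(kP)=H^*(P)\oplus H^*(P,J)$,
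and the second summand is a nilpotent ideal. As $P$ has a unique maximal
elementary abelian subgroup, $H^*(P)_\eta$ is local. So $\CP$ is local
with the same residue field, and we may compute lengths over
$H^*(P)_\eta$. Put $\ell_0=\ell(H^*(P)_\eta)$.

Since $\widehat PJ=0$, we have
$\widehat P\,\CP=\widehat P\,H^*(P)_\eta$. Taking the coefficient of the
identity element shows that this module has length $\ell_0$. The
conjugation module $kP$ has $|P|$ composition factors, all trivial, so
$\ell(\CP)\leq|P|\ell_0$. Equality holds if $P$ is abelian.

If $P$ is not abelian, then $kP$ has a subquotient $M$ which is a
non-split extension of $k$ by $k$. The connecting map in the cohomology
sequence of $M$ is multiplication by a non-zero class in $H^1(P)$. By
Duflot's theorem \cite{Du} the ring $H^*(P)$ is Cohen--Macaulay, so this
class remains non-zero in $H^*(P)_\eta$. Hence
$\ell(H^*(P,M)_\eta)<2\ell_0$, and so $\ell(\CP)<|P|\ell_0$.
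\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (a)}]
By Lemma \ref{nilpotent} and Puig's theorem on nilpotent blocks
\cite[\S 8.11]{Li2}, the algebra $kC'e'$ is Morita equivalent to $kP$. So
by Proposition \ref{local} we have
$$\Lambda:=HH^*(B')_\eta\cong\CP^W,\qquad\CP=HH^*(kP)_\eta .$$
By (Q2) the group $W$ acts faithfully on the residue field of $\CP$.

For a finite group $L$ let $L_p$ be its set of $p$-elements. The central
element $\widehat{L_p}$ annihilates the radical of $kL$; see \cite{Ku}.
Set $z=\widehat{G'_p}\,b'\in Z(B')$. Its image in $\CP$ comes from the
element $z'=\widehat{C'_p}\,e'$. We claim that $z'\neq0$. Let $i$ be a
primitive idempotent of $kC'e'$. Projective characters vanish on
$p$-singular elements, so the coefficient of $1$ in $z'i$ is the image in
$k$ of $\dim(kC'i)/|C'|$. This is non-zero, because $kC'i$ has $|P|$
composition factors, each of height zero. Thus $z'$ is a non-zero central
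element of the socle of $kC'e'$, and it corresponds to a non-zero multiple
of $\widehat P$.

It follows from Lemma \ref{count} that $z$ is non-zero in $\Lambda$. The
degree zero part of $\overline{HH^*(B')}$ is a quotient of $Z(B')$, so $z$
lies in its socle. By \eqref{iso} this degree zero part is $(kD)^E$. As
$p\nmid|E|$, the symmetrising form of $kD$ is non-degenerate on $(kD)^E$,
so the socle of this local algebra is spanned by $\widehat D$. Thus $z$
corresponds to a non-zero multiple of $\widehat D$ in $\CH_\eta$.

Lengths over a local ring are proportional to dimensions over a graded
subfield. Lemma \ref{descent}, applied to $\CH_\eta$ and to $\CP$,
therefore gives
$$|D|=\frac{\ell(\CH_\eta)}{\ell(\widehat D\,\CH_\eta)}
=\frac{\ell(\Lambda)}{\ell(z\Lambda)}
=\frac{\ell(\CP)}{\ell(\widehat P\,\CP)}\leq|P|\leq|D'|=|D| .$$
Equality holds throughout. So $P$ is conjugate to $D'$, and it is abelian
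by Lemma \ref{count}.
\end{proof}

\section{Inertial quotients}\label{inertial}

Section \ref{abelian} now applies to $B'$ as well, and we mark the
corresponding objects with a dash. We have an isomorphism
$\Phi:\CH^E\to\CH'^{E'}$.

Let $\fN$ be the nilradical of $\CH$, and let
$\CR=\bigoplus_j\fN^j/\fN^{j+1}$. This algebra also retains the
cohomological grading, to which the word degree will refer. By \eqref{HHD},
$$\CR=\gr(kD)\ten\textstyle\bigwedge(\Xi)\ten S,\qquad
\fN/\fN^2=(U\oplus\Xi)\ten S,$$
where $U=J(kD)/J(kD)^2\cong k\ten D/D^p$. If $D$ is a product of cyclic
groups of orders $p^{n_i}$, then $\gr(kD)\cong k[u_1,\dots,u_r]/
(u_i^{p^{n_i}})$ for a suitable basis $u_1,\dots,u_r$ of $U$.

Let $\mathfrak n$ be the maximal ideal of $(\CH_\eta)^E$. By Lemma
\ref{descent} we have $((\fN^j)_\eta)^E=\mathfrak n^j$. Since $\CH/\fN^j$
is free over $S$, it follows that $(\fN^j)^E=\CH^E\cap\mathfrak n^j$. So
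$\Phi$ respects these filtrations. As $E$ and $E'$ are $p'$-groups, it
induces an isomorphism
\begin{equation}\label{gr}
\CR^E\cong\CR'^{E'}
\end{equation}
preserving both gradings. We treat \eqref{gr} as an identification, and
set $A=S^E=S'^{E'}$.

\begin{lem}\label{inertia}
Let $\fP$ be a prime of height one in $S$, and let $I$ be the group of all
$\sigma\in E$ with $\sigma(s)-s\in\fP$ for every $s\in S$. Then $I$ is
cyclic of order dividing $p-1$, and there is $d\in S\setminus\fP$ such
that $d\,\CR^I\subseteq S\,\CR^E$.
\end{lem}

\begin{proof}
The space $\fP\cap V$ has dimension at most one, and the $p'$-group $I$
acts trivially on $V/(\fP\cap V)$. As $V$ is faithful and defined over
$\F_p$, the determinant embeds $I$ in $\F_p^\times$.

Since $k$ is infinite, there is $s\in S$ with $\sigma(s)-s\notin\fP$ for
all $\sigma\in E\setminus I$. Write
$f(t)=\prod_{\sigma\in E\setminus I}(t-\sigma(s))=\sum_ia_it^i$. For
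$m\in\CR^I$ we have
$$\sum_ia_i\sum_{\sigma\in E}\sigma(s^im)
=\sum_{\sigma\in E}f(\sigma(s))\,\sigma(m)=dm,
\qquad\text{where }d=\sum_{\sigma\in I}f(\sigma(s)).$$
Finally $d\equiv|I|f(s)\not\equiv0$ modulo $\fP$.
\end{proof}

\begin{pro}\label{linear}
There is an isomorphism $E\cong E'$ such that \eqref{gr} extends to an
equivariant isomorphism of graded algebras $\CR_\eta\cong\CR'_\eta$ which
maps $S$ onto $S'$ and $U$ onto $U'$.
\end{pro}

\begin{proof}
Choose a minimal prime of $S\ten_AS'$ which meets $A$ trivially, and let
$\tilde S$ be the normalisation of the quotient. This is a non-negatively
graded normal domain with $\tilde S_0=k$. It contains $S$ and $S'$ and is
finite over $A$. For odd $p$ it is concentrated in even degrees. Its field
of fractions is the compositum of those of $S$ and $S'$. This field is
Galois over the field of fractions of $A$, and the Galois group $\Gamma$
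maps onto $E$ and onto $E'$.

Set $\mathcal T=\tilde S_\eta\ten_A\CR^E$, with $\Gamma$ acting on the
first factor. Galois descent and \eqref{gr} give
$$\tilde S_\eta\ten_S\CR=\mathcal T=\tilde S_\eta\ten_{S'}\CR' .$$
The group $\Gamma$ acts on $U\subseteq\mathcal T$ through $E$, and on
$U'\subseteq\mathcal T$ through $E'$. We claim that $U=U'$.

Let $u'_i$ be a basis of $U'$ as above, and let $\xi'_j$ be a basis of
$\Xi'$. Every $u\in U$ has the form
$$u=\sum_ic_iu'_i+\sum_jd_j\xi'_j,$$
where $c_i,d_j\in\tilde S_\eta$ are homogeneous of degrees $0$ and $-1$,
respectively. For odd $p$ this forces $d_j=0$.

Let $\tilde\fP$ be a prime of height one in $\tilde S$. Then
$\fP=\tilde\fP\cap S$ has height one, and we define $I$ as in Lemma
\ref{inertia}. Suppose first that $u$ is an eigenvector for $I$. Then
$u^{p-1}$ is fixed by $I$, so
$$d\,u^{p-1}\in S\,\CR^E=S\,\CR'^{E'}\subseteq\tilde S\,\CR' .$$
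Thus the coordinates of $u^{p-1}$ in the monomial basis of
$\gr(kD')\ten\bigwedge(\Xi')$ have no pole at $\tilde\fP$. For $p=2$ these
coordinates are the $c_i$ and $d_j$. For odd $p$, the coordinate at the
non-zero monomial $(u'_i)^{p-1}$ is $c_i^{p-1}$. In either case the $c_i$
and $d_j$ have no pole at $\tilde\fP$. Since $U$ is spanned by
eigenvectors for $I$, this is true for all $u\in U$.

As $\tilde S$ is normal and $\tilde\fP$ was arbitrary, all $c_i$ and $d_j$
lie in $\tilde S$. Their degrees show that $c_i\in k$ and $d_j=0$. Hence
$U\subseteq U'$, and the claim follows by symmetry.

The modules $U$ and $U'$ are faithful for $E$ and $E'$. So the maps from
$\Gamma$ to $E$ and to $E'$ have the same kernel, which must be trivial.
Thus $E=\Gamma=E'$ and $S=\tilde S=S'$, and
$\CR_\eta=\mathcal T=\CR'_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (b)}]
Identify $E$ with $E'$ by Proposition \ref{linear}. The subspace
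$U_j=\{u\in U: u^{p^j}=0\text{ in }\CR\}$ is the image in $U$ of
$k\ten(D_1\times\dots\times D_j)$, and it is mapped onto $U'_j$. Taking
successive quotients, we obtain isomorphisms of $kE$-modules
$$k\ten D_j/D_j^p\cong k\ten D'_j/(D'_j)^p .$$
By the Noether--Deuring theorem, $D_j/D_j^p\cong D'_j/(D'_j)^p$ as
$\F_pE$-modules. Since $p\nmid|E|$, the groups $D_j$ and $D'_j$ are
projective modules for $(\mathbb Z/p^j\mathbb Z)E$, so they are determined
by their reductions modulo $p$. Hence $D\cong D'$ equivariantly for $E$.
\end{proof}

\section{Brauer correspondents}\label{brauer}

We continue to identify $E$ with $E'$, and compare the classes $\alpha$
and $\alpha'$ of \eqref{KP}. We use the change of comultiplication of
Avrunin and Scott \cite{AS}, and generic $\pi$-points in the sense of
Friedlander and Pevtsova \cite{FP}.

\begin{pro}\label{twist}
We have $\alpha=\alpha'$ in $H^2(E,k^\times)$.
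\end{pro}

\begin{proof}
\emph{Step 1: transport of a simple module.}
The isomorphism $S\cong S'$ identifies the residue fields of $\CH_\eta$
and $\CH'_\eta$, and hence their subfields of $q$-th powers. By Lemma
\ref{descent}, the map $\Phi$ extends to an $E$-equivariant isomorphism
$\Psi:\CH_\eta\to\CH'_\eta$. On associated graded algebras this is the
isomorphism of Proposition \ref{linear}, since the two maps agree on
invariants and on $q$-th powers. Let $\epsilon:\CH\to H^*(D)$ and
$\epsilon':\CH'\to H^*(D')$ be the actions on the trivial modules. Their
kernels are generated by $J(kD)$ and $J(kD')$. Since $U$ corresponds to
$U'$, we have
\begin{equation}\label{kernels}
\Psi(\ker\epsilon)_\eta+(\fN'^2)_\eta=(\ker\epsilon')_\eta+(\fN'^2)_\eta .
\end{equation}

Let $T_0$ be a simple $k_\alpha E$-module, of dimension $s$ say, and let
$D$ act trivially on it. Apply Proposition \ref{ab} (ii) to $B$, then
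Lemma \ref{stable}, then Proposition \ref{ab} (ii) to $B'$, and finally
Lemma \ref{descent}. We obtain a $k_{\alpha'}(D'\rtimes E)$-module $T$ and
an $E$-equivariant isomorphism of graded algebras
\begin{equation}\label{ext}
\Ext^*_{kD'}(T,T)_\eta\cong H^*(D)_\eta\ten\End_k(T_0),
\end{equation}
under which $\CH'_\eta$ acts on the right side through
$\epsilon\Psi^{-1}$.

\emph{Step 2: a Hopf algebra structure.}
Choose $E$-stable complements $X_j$ to $J(kD'_j)^2$ in $J(kD'_j)$, and let
$x_1,\dots,x_r$ be a union of bases of the $X_j$. Then
$kD'=k[x_1,\dots,x_r]/(x_i^{p^{n_i}})$, where $n_i=j$ for $x_i\in X_j$.
Declare the $x_i$ to be primitive. For this Hopf algebra structure,
$\Ext^*_{kD'}(T,T)$ is the cohomology of the module $\End_k(T)$, and so it
is a module over $H^*(D')=\Ext^*_{kD'}(k,k)$. This action factors through
an algebra homomorphism $\sigma:H^*(D')\to\CH'$ with
$\epsilon'\sigma=\mathrm{id}$; see the appendix of \cite{PeW}.

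Since $\CH'$ is the sum of $\sigma(H^*(D'))$ and $\ker\epsilon'$, it
follows from \eqref{kernels} that
$$\epsilon\Psi^{-1}\sigma:H^*(D')_\eta\to H^*(D)_\eta$$
is surjective modulo the square of the maximal ideal. Hence it is
surjective. The two rings have the same length, as $D\cong D'$, so it is
an isomorphism. By \eqref{ext}, the localised cohomology of $\End_k(T)$ is
therefore free of rank $s^2$ over $H^*(D')_\eta$. A homogeneous basis,
with denominators cleared, gives a map of $kD'$-modules
\begin{equation}\label{basis}
\bigoplus_{i=1}^{s^2}\Omega^{m_i}(k)\to\End_k(T)
\end{equation}
whose cone $M$ in the stable category has zero localised cohomology. All
composition factors of $M$ are trivial, so some non-nilpotent homogeneous
class in $H^*(D')$ annihilates $\Ext^*_{kD'}(M,M)$.

\emph{Step 3: a generic point.}
The elements $x_i^{p^{n_i-1}}$ span an $E$-stable subspace of $kD'$. Let
$K=k(a_1,\dots,a_r)$ be the field of rational functions on this space,
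with its natural action of $E$, and let
$$\pi=\sum_ia_ix_i^{p^{n_i-1}}\in KD'$$
be the tautological element. It is primitive and $E$-invariant, and
$\pi^p=0$. Thus $\Pi=K[\pi]$ is a Hopf subalgebra of $KD'$ of dimension
$p$. The class $y_i\in H^2(D')$ attached to the relation
$x_i^{p^{n_i}}=0$ restricts to $a_i^p$ times a fixed periodicity class of
$\Pi$. Every non-nilpotent homogeneous class in $H^*(D')$ has a power
which is a non-zero polynomial in the $y_i$. So it restricts to a unit in
the Tate cohomology of $\Pi$.

This has two consequences. First, $M$ becomes projective over $\Pi$. Write
$T_K=K\ten T$. Then \eqref{basis} shows that the stable endomorphism
algebra $\underline{\End}_\Pi(T_K)$ has dimension $s^2$ over $K$. Second,
restriction to $\Pi$ extends to $\Ext^*_{kD'}(T,T)_\eta$. In degree zero,
\eqref{ext} then gives a unitary $E$-equivariant homomorphism
$$K\ten\End_k(T_0)\to\underline{\End}_\Pi(T_K).$$
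The source is simple of dimension $s^2$, so this is an isomorphism. Hence
the non-projective part of $T_K$ is a direct sum of $s$ copies of a single
Jordan block for $\pi$. It follows that
$$F=\ker(\pi\,|\,T_K)/\pi^{p-1}T_K$$
has dimension $s$ over $K$.

\emph{Step 4: the factor sets.}
The group $E$ acts projectively and semilinearly on $F$ with factor set
$\alpha'$, compatibly with the action of $\End_k(T_0)$. So it acts on the
one-dimensional $K$-space $\Hom_{\End_k(T_0)}(T_0,F)$ with factor set
$\alpha'\alpha^{-1}$. Thus $\alpha'\alpha^{-1}$ becomes trivial in
$H^2(E,K^\times)$. The group $K^\times/k^\times$ is free abelian on the
prime ideals of $k[a_1,\dots,a_r]$ generated by irreducible polynomials,
and $E$ permutes this basis. Hence $H^1(E,K^\times/k^\times)=0$, and the
map $H^2(E,k^\times)\to H^2(E,K^\times)$ is injective. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (c)}]
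The proof of (b) and Proposition \ref{twist} use the same identification
of $E$ with $E'$. Together they give
$\CO_\alpha(D\rtimes E)\cong\CO_{\alpha'}(D'\rtimes E')$. Now apply
Proposition \ref{ab} (iii), and reduce modulo the maximal ideal of $\CO$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{broue}, \ref{AR} and \ref{anchors}]
Derived equivalent blocks are stably equivalent of Morita type \cite{Ri},
and a block with a normal defect group is its own Brauer correspondent. So
Corollary \ref{broue} follows from Theorem \ref{main} (c). For a block
with abelian defect groups, the weight conjecture says that the block and
its Brauer correspondent have equally many simple modules. Hence Corollary
\ref{AR} follows from Theorem \ref{main} (a) and (c). Finally, the anchors
of a character in a block with abelian defect groups are those defect
groups, by \cite[Theorem 1.3 (c)]{KKL}. Thus Corollary \ref{anchors}
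follows from Theorem \ref{main} (a) and (b).
\end{proof}

\end{document}
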